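\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Rp}{Re}
\DeclareMathOperator{\Ip}{Im}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\CC{\mathbb C}
\def\OO{\mathcal O}
\def\QQ{\mathcal Q}
\def\FF{\mathcal F}
\def\DD{\mathcal D}
\def\one{\mathbf 1}
\def\uns{\mathrm u}
\def\sta{\mathrm s}
\def\inn{\mathrm{in}}

\title[Embedded solitary waves in stratified fluids]{On a countable sequence of embedded solitary waves for the Euler equations of a stratified fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a stratified fluid, a long wave of the second fastest mode travels at the same speed as a short wave of the fastest mode. The state of rest is then a saddle-center point, and the Korteweg--de Vries soliton is expected to acquire oscillatory tails. We prove that the full Euler equations nevertheless have true solitary waves at a sequence of speeds. This holds under a free surface or a rigid lid, for every stable density profile, continuous or layered, whose Korteweg--de Vries coefficient is nonzero. We also prove an asymptotic formula for the exponentially small splitting of separatrices, and show that its Stokes constant is nonzero for generic profiles. For such profiles there is no small solitary wave of this mode with one hump, but there are solitary waves with $N$ humps for every $N\ge2$.
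\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A solitary wave is called \emph{embedded} if some linear periodic wave has the same speed. In spatial dynamics it is a homoclinic orbit to a saddle-center point. Such orbits are exceptional, and one usually finds generalized solitary waves with small periodic tails instead \cite{Lombardi}.

Alfimov, Medvedeva and Pelinovsky \cite{AMP} predicted that in certain singularly perturbed models the tails vanish along a sequence of parameter values. Baldom\'a, Guardia and Pelinovsky \cite{BGP} proved this for
\begin{equation}\label{eq:BGP}
\eps^2u''''+(1-\eps^2)u''-u+u^2+2\gamma u^3=0,\qquad -\tfrac19<\gamma<0,
\end{equation}
which describes traveling waves of a model for shallow water. Since the tails are exponentially small, a truncated model cannot decide whether embedded solitary waves exist in the equations of fluid mechanics themselves.

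The classical setting for this question is that of internal waves. A stratified fluid has long-wave speeds $c_0>c_1>\cdots$. Solitary waves with $c>c_0$ have a well developed theory \cite{Turner,AT,CWW}. In a homogeneous fluid with a free surface, with any vorticity and no stagnation, there are no others \cite{KLW}. Under a free surface, however, $c_0$ belongs to the surface mode, and the usual internal solitary waves travel at speeds near $c_1$. Under a rigid lid, $c_1$ is the speed of the so-called mode-2 waves. In both cases the waves are embedded.

Akylas and Grimshaw \cite{AG} showed formally that such waves of small amplitude have, in general, exponentially small tails. Generalized solitary waves were constructed for two layers by Sun and Shen \cite{SS}. Numerical computations have found waves without tails at special parameter values \cite{DBM1,DBM2}, and waves with several humps in a long-wave model \cite{BCM}. We know of no proof that a true solitary wave with $c<c_0$ exists, apart from symmetric Boussinesq configurations where a reflection removes the resonance. Nor do we know of a proof that the tails of \cite{AG} are present. This paper gives both proofs.

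\subsection{Main model}

Consider a two-dimensional, inviscid, incompressible fluid over a flat bed, under gravity $g$. At rest it has depth $d$ and a nonincreasing density $\rho:[0,d]\to(0,\infty)$, which may have jumps. The upper boundary is a free surface (F) or a rigid lid (L). We call $\rho$ a \emph{stratification}. In order to have two modes, we exclude the homogeneous fluid and, in case (L), the fluid with two homogeneous layers.

In a frame moving with speed $c$, let $z+w(x,z)$ be the height of the streamline whose height at rest is $z$. Put
\[
\lambda=\frac g{c^2},\qquad \ell(p,q)=\frac{p^2+q^2}{2(1+q)}.
\]
The velocity is $c(1,w_x)/(1+w_z)$, and we write $c^2\sigma$ for the pressure minus its value at rest on the same streamline. The steady Euler equations reduce to Bernoulli's law and the balance of vertical momentum (see \cite{Turner}):
\begin{equation}\label{eq:euler}
\begin{gathered}
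\sigma=\rho\big(\ell_q(\nabla w)-\lambda w\big),\qquad
\rho\,\partial_x\ell_p(\nabla w)+\sigma_z+\lambda\rho w_z=0,\\
w(x,0)=0,\qquad \sigma(x,d)=0\ \text{ (F)}\quad\text{or}\quad w(x,d)=0\ \text{ (L)}.
\end{gathered}
\end{equation}
A \emph{solution} is a Lipschitz function $w$ with $\inf(1+w_z)>0$ and $U=(w_x,\sigma)\in C^1(\R;H^1(0,d)^2)$. In particular, the pressure is continuous across interfaces. Its \emph{size} is $\sup_x\|U\|_{H^1}$, and it is \emph{small} if its size is below a constant that depends only on $\rho$. A \emph{solitary wave} is a nonzero solution with $\|U\|_{H^1}\to0$ as $|x|\to\infty$.

Let $\mathcal V$ be the space of $\varphi\in H^1(0,d)$ that vanish at $0$ and, in case (L), at $d$. The linear modes $e^{\pm\sqrt{\nu_j}x}\phi_j(z)$ are given by the Sturm--Liouville problem
\[
\int_0^d\rho\big[\phi_j'\varphi'-\lambda(\phi_j\varphi)'\big]dz=\nu_j\int_0^d\rho\phi_j\varphi\,dz\quad(\varphi\in\mathcal V),\qquad \int_0^d\rho\phi_j^2\,dz=1 .
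\]
Its eigenvalues $\nu_0<\nu_1<\cdots$ are simple and analytic in $\lambda$, and they are positive at $\lambda=0$. We have $\int\rho(\varphi^2)'=\int\varphi^2d\mathfrak m$ for a positive measure $\mathfrak m$ with at least two points in its support. Hence $\nu_0$ and $\nu_1$ have unique zeros $\lambda_0<\lambda_1$, at which their derivatives are negative. The long-wave speeds are $c_j=\sqrt{g/\lambda_j}$.

For $c\ge c_1$ close to $c_1$ we define $\eps\ge0$, $\omega>0$ and $\beta$ by
\[
\nu_1=\eps^2,\qquad \nu_0=-\omega^2,\qquad \beta=\int_0^d\rho\,(\phi_1')^3dz .
\]
We use $\eps$ as the parameter; $c-c_1$ is of order $\eps^2$. The values of $\omega,\beta$ at $\eps=0$ are denoted by $\omega_0,\beta_0$. Up to normalization, $\beta_0$ is the quadratic coefficient of the Korteweg--de Vries (KdV) equation for this mode, whose soliton is $w=A_*(x)\phi_1(z)$ with
\[
A_*(x)=\frac{\eps^2}{\beta}\sech^2\frac{\eps x}2 .
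\]
We put $A_j(x)=\int_0^d\rho w\phi_j\,dz$, and say that a solitary wave has $N$ \emph{humps} if $\beta A_1$ has exactly $N$ local maxima.

\subsection{Main results and the method of proof}

Our first result needs only the hypothesis that makes the KdV soliton exist.

\begin{theorem}\label{thm:exist}
Let $\rho$ be any stratification with $\beta_0\ne0$. There is a sequence $\eps_n\to0$ for which \eqref{eq:euler} has an even, exponentially decaying solitary wave of size $\OO(\eps_n^2)$ with one or two humps. More precisely, for each small $\bar\eps>0$, the number of such parameter values in $[\eps,\bar\eps]$ is at least $(1-o(1))\,\omega_0^2\eps^{-2}$ as $\eps\to0$.
\end{theorem}

The next theorem measures the splitting of the separatrices.

\begin{theorem}\label{thm:split}
Let $\beta_0\neq0$. For small $\eps>0$ there is, up to translation, exactly one nonzero small solution $w^\uns$ that tends to zero as $x\to-\infty$. Place the first critical point of $A_1$ at $x=0$, and let $w^\sta(x,z)=w^\uns(-x,z)$. Then
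\begin{equation}\label{eq:split}
\delta:=\int_0^d\rho\,(w^\uns_x-w^\sta_x)(0,z)\,\phi_0\,dz=\big(\Theta+o(1)\big)e^{-\pi\omega_0/\eps}\qquad(\eps\to0),
\end{equation}
where $\Theta=\Theta(\rho)\in\R$ is the constant defined in \eqref{def:Theta}.
\end{theorem}

When the Stokes constant $\Theta$ is nonzero, we determine which numbers of humps occur.

\begin{theorem}\label{thm:humps}
Assume that $\beta_0\ne0$ and $\Theta\ne0$.
\begin{enumerate}
\item For small $\eps>0$ there is no small solitary wave with one hump.
\item For every $N\ge2$ there is a sequence of values $\eps\to0$ for which \eqref{eq:euler} has an even, exponentially decaying solitary wave with $N$ humps. It satisfies
\[
w=\sum_{j=1}^NA_*(x-x_j)\phi_1(z)+\OO(\eps^4),\qquad x_{j+1}-x_j=\frac{2\pi\omega_0+o(1)}{\eps^2}.
\]
\item For $N=2$ one can take
\[
\eps_n=\frac{\omega_0}{\sqrt n}\Big[1+\OO\Big(\frac{\log n}{\sqrt n}\Big)\Big].
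\]
\end{enumerate}
\end{theorem}

These hypotheses are generic. The proof of this fact uses no numerical computation.

\begin{theorem}\label{thm:generic}
The conditions $\beta_0\ne0$ and $\Theta\ne0$ both hold
\begin{enumerate}
\item on an open set of full measure of thicknesses $d_1,\dots,d_n>0$ and densities $\rho_1>\dots>\rho_n>0$ of a fluid with $n$ homogeneous layers, where $n\ge2$ in case {\rm(F)} and $n\ge3$ in case {\rm(L)};
\item on an open and dense set of stratifications in $C^m([0,d])$, for each $0\le m\le\infty$.
\end{enumerate}
\end{theorem}

The mechanism differs from that of \cite{AMP,BGP}. There the limiting orbit has two pairs of complex singularities closest to the real line, and their contributions cancel. Our orbit $A_*$ has only one such pair. What helps us is a sign. In \eqref{eq:BGP} the fast oscillations carry negative energy, and an orbit that has excited them escapes on its return to the origin. For internal waves they carry positive energy. The unstable orbit is then trapped and performs further loops, and the oscillations created in different loops can cancel.

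\subsection{Exponentially small splitting and multi-round orbits}

Multi-round homoclinic orbits near a \emph{given} loop to a saddle-center were studied by Mielke, Holmes and O'Reilly \cite{MHO} and by Grotta Ragazzo \cite{GR}. Our problem is a singular limit, the $0^2i\omega$ resonance. For analytic Hamiltonians with our sign of the energy, J\'ez\'equel, Bernard and Lombardi \cite{JBL} found multi-round orbits homoclinic to small periodic orbits, and left open the case of the equilibrium. Gelfreich and Lerman \cite{GL} expected that, for generic reversible systems, that case occurs along a sequence of parameter values. The closest result is due to Baldom\'a, Giralt and Guardia \cite{BGG}. They deduced a sequence of two-round homoclinic orbits in the restricted three-body problem from a splitting formula with a nonzero Stokes constant.

We use the same geometric idea as \cite{MHO,BGG}, namely reversibility combined with fast rotation near the saddle-center. Theorem~\ref{thm:rounds} below needs neither analyticity nor a lower bound for the splitting, and it treats any number of rounds. It proves the expectation of \cite{GL} for this sign of the energy.

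Splitting formulas are usually proved by Lazutkin's method of matching near complex singularities; see the account in \cite{BGP}. Center manifolds are not analytic, so here one must work with the partial differential equation itself. This difficulty was overcome by Sun \cite{Sun} for capillary-gravity waves with Bond number near $1/3$. We work with the Fourier transform, and give a rigorous form to the formal wavenumber method of Akylas and Yang \cite{AY}. The steps are as follows.
\begin{enumerate}
\item Reduce \eqref{eq:euler} to a smooth system in $\R^4$ (Proposition~\ref{prop:reduce}).
\item Compute the return map with errors that are small \emph{relative} to the distance from the stable manifold (Proposition~\ref{prop:passage}), and deduce the existence of homoclinic orbits (Theorem~\ref{thm:rounds}).
\item Solve the inner equation, which is a Volterra equation in the wavenumber (Theorem~\ref{thm:inner}).
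\item Glue $w^\uns$ to $w^\sta$, and show that the rescaled Fourier transform of the result converges to the inner solution (Section~\ref{sec:difference}).
\item Continue $\Theta$ analytically in $\rho$, up to a fluid with a very heavy bottom layer (Appendix~\ref{app:generic}).
\end{enumerate}

\subsection{Further directions}

We do not evaluate $\Theta$ for a prescribed profile. When $\beta_0$ is small, the KdV equation acquires a cubic term, and we expect the mechanism of \cite{BGP} to produce waves with one hump. Modes slower than $c_1$ resonate with several wavenumbers, so the speed alone should not suffice to remove their tails. The stability of the waves found here is open.

\section{Details of the proof}\label{sec:details}

In this section we state the intermediate results and deduce Theorems~\ref{thm:exist} and~\ref{thm:humps}. We assume $\beta_0\ne0$ and put $b=\frac32\beta$. The notation $f\lesssim g$ means $f\le Cg$ with $C$ independent of small $\eps$, and $f\asymp g$ means $f\lesssim g\lesssim f$.

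\subsection{The reduced system}

The next three statements are proved in Section~\ref{sec:manifolds}.

\begin{proposition}\label{prop:reduce}
For $\lambda$ near $\lambda_1$, the small solutions of \eqref{eq:euler} correspond bijectively to the small solutions $X=(A_0,B_0,A_1,B_1)$ on $\R$ of a system
\begin{equation}\label{eq:reduced}
A_j'=B_j,\qquad B_j'=\nu_jA_j+F_j(X,\lambda),\qquad j=0,1,
\end{equation}
with the following properties. All functions involved are of class $C^6$ in $(X,\lambda)$.
\begin{enumerate}
\item $F_j=\OO(|X|^2)$ is even in $(B_0,B_1)$. The coefficient of $A_1^2$ in $F_1$ is $-b+\OO(\eps^2)$.
\item There is a first integral $\mathcal H=\frac12\sum_j(B_j^2-\nu_jA_j^2)+\OO(|X|^3)$, even in $(B_0,B_1)$.
\item $w(x,\cdot)\in W^{1,\infty}$ and $U(x)\in (H^1)^2$ are functions of $X(x)$, with $w$ even in $(B_0,B_1)$ and
\[
w=A_0\phi_0+A_1\phi_1+\OO(|X|^2),\qquad w_x=B_0\phi_0+B_1\phi_1+\OO(|X|^2).
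\]
\end{enumerate}
\end{proposition}

\subsection{The outer scale}

Let $\gamma$ be the coefficient of $A_1^2$ in $F_0$. We introduce $t=\eps x$ and $Y=(u,v,\zeta)\in\R^2\times\CC$ by
\[
\Gamma=\omega A_0-iB_0-\frac\gamma\omega A_1^2,\qquad (A_1,B_1,\Gamma)=\frac1b(\eps^2u,\eps^3v,\eps^3\zeta).
\]

\begin{lemma}\label{lem:scaled}
For $|Y|\le3$, system \eqref{eq:reduced} and its first integral become
\begin{equation}\label{eq:scaled}
\begin{gathered}
\dot u=v,\qquad \dot v=u-u^2+\eps g_1,\qquad \dot\zeta=i\Omega\zeta+\eps g_2,\qquad \Omega=\omega/\eps,\\
H=\tfrac12(v^2-u^2+|\zeta|^2)+\tfrac13u^3+\eps g_3 .
\end{gathered}
\end{equation}
The functions $g_j(Y,\eps)$ vanish at $Y=0$ and satisfy
\[
|D_Yg_1|+|D_Yg_2|\lesssim|Y|,\qquad |D_Yg_3|\lesssim|Y|^2,\qquad |g_1(u,v,0)|\lesssim\eps(u^2+v^2).
\]
The involution $\Psi(u,v,\zeta)=(u,-v,\bar\zeta)$ reverses the flow and preserves $H$.
\end{lemma}

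The limiting homoclinic orbit is $u_0(t)=\frac32\sech^2(t/2)$.

\begin{proposition}\label{prop:unstable}
For small $\eps>0$, system \eqref{eq:scaled} has a solution $Y^\uns$ on $\R$, continuous in $\eps$, such that $|Y^\uns|\le2$, $v^\uns>0$ for $t<0$, $v^\uns(0)=0$, and
\[
|u^\uns-u_0|+|v^\uns-\dot u_0|\lesssim\eps^2e^t,\qquad |\zeta^\uns|\lesssim\eps e^{2t}\qquad(t\le1).
\]
Every nonzero small solution of \eqref{eq:reduced} that tends to zero at $-\infty$ is a translate of this one.
\end{proposition}

This proves the first assertion of Theorem~\ref{thm:split}. The stable solution is $Y^\sta(t)=\Psi Y^\uns(-t)$.

\subsection{The return map}

Let $\Sigma$ be the set of points near $(\frac32,0,0)$ with $v=0$ and $H=0$. It is a graph $u=u(\zeta)$, and we label its points by $\xi=\zeta-\zeta^\sta(0)$. Since $\delta=2B_0^\uns(0)$, the label of $Y^\uns(0)$ is
\begin{equation}\label{eq:xi1}
\xi_1=2i\Ip\zeta^\uns(0)=-ib\,\eps^{-3}\delta=\OO(\eps).
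\end{equation}
The following two results are proved in Section~\ref{sec:passage}.

\begin{proposition}\label{prop:passage}
There is $r_0>0$ such that the following holds for small $\eps$ and $0<|\xi|\le r_0$. Let $Y$ start at the point of $\Sigma$ with label $\xi$. The first two positive zeros $T$ and $T+T'$ of $v$ exist, are simple, and depend continuously on $(\xi,\eps)$. The point $Y(T+T')$ lies in $\Sigma$, with label $\xi'$, and
\begin{gather}
\zeta(T)=e^{i\Omega T}\xi\,(1+\OO(\eps)),\qquad \xi'=\xi_1+e^{i\Omega(T+T')}\xi\,(1+\OO(\eps)),\label{eq:return}\\
T,\ T'=\log(12/|\xi|)+o(1)\qquad\text{as }(\xi,\eps)\to0.\label{eq:time}
\end{gather}
Moreover, $Y(t)$ is within $\OO(|\xi|)$ of $Y^\sta(t)$ on $[0,T]$, and of $Y^\uns(t-T-T')$ on $[T,T+T']$.
\end{proposition}

In particular, $Y^\uns$ is a homoclinic orbit with one hump if and only if $\xi_1=0$. When $\xi_1\neq0$ we define the phase
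\[
\psi(\eps)=\Omega\,T(\xi_1)=\frac\omega\eps\Big(\log\frac{12}{|\xi_1|}+o(1)\Big).
\]

\begin{theorem}\label{thm:rounds}
Let $\eps_0$ be small, and let $J\subset(0,\eps_0]$ be an interval on which $\xi_1\ne0$.
\begin{enumerate}
\item If two values of $\psi$ on $J$ differ by $M$, then $Y^\uns$ is a symmetric homoclinic orbit with two humps for at least $M/\pi-2$ values of $\eps\in J$.
\item If $\psi$ is unbounded on $J$, then for every $N\ge2$ there is $\eps\in J$ for which $Y^\uns$ is a symmetric homoclinic orbit with $N$ humps. The maximum points $t_j$ of $u^\uns$ satisfy $t_{j+1}-t_j=2\log(1/|\xi_1|)+\OO(1)$, and
\[
u^\uns=\sum_ju_0(t-t_j)+\OO(\eps^2+|\xi_1|),\qquad \zeta^\uns=\OO(\eps).
\]
\end{enumerate}
Consequently, either there is a homoclinic orbit with one hump for all small $\eps$, or for every $N\ge2$ there is one with $N$ humps along a sequence $\eps\to0$.
\end{theorem}

This theorem holds for every system \eqref{eq:reduced} with properties (1) and (2) of Proposition~\ref{prop:reduce} and $b\ne0$ at $\eps=0$.

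\begin{proof}[Proof of Theorem~\ref{thm:exist}]
If $\xi_1$ vanishes identically on $[\eps,\bar\eps]$, every value in this interval gives a wave with one hump. If $\xi_1$ has a zero there but does not vanish identically, then $\psi$ is unbounded on a component of $\{\xi_1\ne0\}$. Theorem~\ref{thm:rounds} then gives infinitely many values with two humps. Finally, suppose that $\xi_1$ has no zero in $[\eps,\bar\eps]$. By \eqref{eq:split} and \eqref{eq:xi1}, $\psi(\eps)\ge(1-o(1))\pi\omega_0^2\eps^{-2}$. We apply Theorem~\ref{thm:rounds} with $M=\psi(\eps)-\psi(\bar\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:humps}]
By \eqref{eq:split}, $\xi_1\ne0$ for all small $\eps$. Together with Proposition~\ref{prop:unstable}, this gives (1). Moreover,
\[
\log\frac1{|\xi_1|}=\frac{\pi\omega_0}\eps+\OO(|\log\eps|),\qquad \psi=\frac{\pi\omega_0^2}{\eps^2}+\OO\Big(\frac{|\log\eps|}\eps\Big).
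\]
So (2) follows from Theorem~\ref{thm:rounds} and Proposition~\ref{prop:reduce}. By \eqref{eq:return}, $\zeta^\uns(T)$ has a continuous argument $\psi\pm\frac\pi2+\OO(\eps)$. For each large $n$ we choose $\eps_n$ at which this argument equals $n\pi$. Then $Y^\uns(T)$ is fixed by $\Psi$, which gives (3).
\end{proof}

\subsection{The inner scale}\label{sec:innerscale}

We use the Fourier transform $\hat f(k)=\frac1{2\pi}\int e^{-ikx}f\,dx$ and the space $E=L^\infty(0,d;\CC^2)$. Expand the nonlinearity as
\[
Q(p,q)=\nabla\ell(p,q)-(p,q)=\sum_{j\ge2}Q_j,\qquad Q_2=-\big(pq,\ \tfrac12p^2+\tfrac32q^2\big).
\]
We regard $Q_j$ as a symmetric $j$-linear map on $E$; its norm is at most $C^j$. On the Fourier side $Q$ becomes $\QQ[W]=\sum_j\QQ_j(W,\dots,W)$, where
\[
\QQ_j(W_1,\dots,W_j)(k)=\int_{\R^{j-1}}Q_j\big(W_1(k_1),\dots,W_j(k_j)\big)\,dk_2\cdots dk_j,\qquad k_1=k-\sum_{l\ge2}k_l .
\]
For $f=(f^1,f^2)\in E$ and $k^2\ne-\nu_j$, let $y\in\mathcal V$ solve
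\begin{equation}\label{eq:linear}
\int_0^d\rho\big[(y'+f^2)\varphi'-ik(iky+f^1)\varphi-\lambda(y\varphi)'\big]dz=0\qquad(\varphi\in\mathcal V),
\end{equation}
and put $G(k)f=(iky,y')$. We also put
\[
e_j(k)=(ik\phi_j,\phi_j'),\qquad \Lambda_j(k)f=\int_0^d\rho\,(f^2\phi_j'-ikf^1\phi_j)\,dz .
\]
The following lemma is proved in Appendix~\ref{app:G}.

\begin{lemma}\label{lem:G}
The operator
\[
G(k)+\frac{e_1(k)\Lambda_1(k)}{k^2+\eps^2}+\frac{e_0(k)\Lambda_0(k)}{k^2-\omega^2}
\]
on $E$ is holomorphic and bounded in a fixed strip around $\R$, uniformly for small $\eps\ge0$.
\end{lemma}

The transform of the KdV soliton satisfies
\begin{equation}\label{eq:Ahat}
b\hat A_*(k)=\frac{3k}{\sinh(\pi k/\eps)},\qquad (k^2+\eps^2)\hat A_*=b\,\hat A_**\hat A_* .
\end{equation}
Multiplication by $e^{\pi k/\eps}$ moves the origin to a pole of $A_*$, and it commutes with convolutions. As $\eps\to0$, the function $e^{\pi k/\eps}b\hat A_*$ tends to $6\max(k,0)$. For $\eps=0$ we \emph{define} $b\hat A_*=6\max(k,0)$; the second identity in \eqref{eq:Ahat} still holds. The \emph{inner equation} is
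\begin{equation}\label{eq:inner}
W(k)=G(k)\QQ[W](k),\qquad 0<k<\omega_0,
\end{equation}
with $\eps=0$, for functions that vanish outside $(0,\omega_0)$.

\begin{theorem}\label{thm:inner}
The iterates of $W\mapsto G\QQ[W]$, starting from $\hat A_*e_1$, converge to a solution $W^\inn$ of \eqref{eq:inner} with
\[
W^\inn(k)=\frac{4k}{\beta_0}e_1(k)+\OO\Big(\frac{k^{5/2}}{\omega_0-k}\Big).
\]
The function $\QQ[W^\inn]$ is $\OO(k^3)$ and is continuous on $(0,\omega_0]$.
\end{theorem}

This is proved in Section~\ref{sec:inner}. The Stokes constant is
\begin{equation}\label{def:Theta}
\Theta=2\pi\,\Lambda_0(\omega_0)\,\QQ[W^\inn](\omega_0).
\end{equation}
Formula \eqref{eq:split} is proved in Section~\ref{sec:difference}. It implies that $\Theta$ is real.

\section{The invariant manifolds}\label{sec:manifolds}

\subsection{Proof of Proposition~\ref{prop:reduce}}

We use the center manifold theorem in Hilbert spaces \cite{Mielke}, \cite[Chapter 2]{HI}, in the following form. Let $\mathcal Z\subset\mathcal X$ be Hilbert spaces. Let $\mathbf F$ be a smooth map from a neighborhood of $(0,\lambda_1)$ in $\mathcal Z\times\R$ to $\mathcal X$, with $\mathbf F(0,\lambda)=0$, and let $L=D_U\mathbf F(0,\lambda_1)$. Assume that the spectrum of $L$ in some strip around $i\R$ consists of finitely many imaginary eigenvalues of finite multiplicity, and that $\|(ik-L)^{-1}\|_{\mathcal X\to\mathcal X}\lesssim1/|k|$ for large real $k$. Then, for $\lambda$ near $\lambda_1$, the equation $U_x=\mathbf F(U,\lambda)$ has a locally invariant manifold in $\mathcal Z$ which contains all solutions that are small on $\R$. It is a graph over the center subspace, tangent to it at $(0,\lambda_1)$, and of any prescribed finite smoothness in $(U,\lambda)$. It inherits reversibility.

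The use of slope and pressure as unknowns, which allows rough densities, follows James \cite{James}. Let $\mathcal X=L^2(0,d)^2$. Let $\mathcal Z$ be the space of $U=(p,\sigma)\in H^1(0,d)^2$ with $p(0)=0$, and with $\sigma(d)=0$ in case (F) or $p(d)=0$ in case (L). Bernoulli's law reads
\[
w_z=\Big(\frac{1+p^2}{1-2\sigma/\rho-2\lambda w}\Big)^{1/2}-1,\qquad w(0)=0 .
\]
For small $U\in\mathcal Z$ it determines $w\in W^{1,\infty}$ as an analytic function of $(U,\lambda)$. With $q=w_z$, every small solution of \eqref{eq:euler} satisfies
\begin{equation}\label{eq:evolution}
\ell_{pp}p_x+\ell_{pq}p_z=-\sigma_z/\rho-\lambda q,\qquad \sigma_x=\rho(\ell_{pq}p_x+\ell_{qq}p_z-\lambda p).
\end{equation}
This has the form $U_x=\mathbf F(U,\lambda)$ with $\mathbf F$ analytic, and it is reversible under $p\mapsto-p$.

Conversely, let $U\in C^1(\R;\mathcal Z)$ be a small solution of \eqref{eq:evolution}. Differentiating Bernoulli's law, we find that $y=w_x-p$ satisfies $\ell_{qq}y_z=\lambda y$ and $y(0)=0$. Hence $w_x=p$. In case (F), $w$ therefore solves \eqref{eq:euler}. In case (L), $w(d)$ is a first integral, and $w$ solves \eqref{eq:euler} if this integral is zero.

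The operator $L$ is a bounded perturbation of $(p,\sigma)\mapsto(-\sigma_z/\rho,\rho p_z)$. The latter is self-adjoint for the norm $\int(\rho|p|^2+|\sigma|^2/\rho)$ and has compact resolvent. This gives the resolvent bound.

To find the spectrum, replace $\sigma$ by the solution $w$ of $w_z=\sigma/\rho+\lambda w$, $w(0)=0$. In case (F), $L$ becomes $(w,p)\mapsto(p,\mathcal Aw)$, where $\mathcal A\phi_j=\nu_j\phi_j$. Its eigenvalues are $\pm\sqrt{\nu_j}$, and its center subspace has dimension four. In case (L) the same holds on the hyperplane $w(d)=0$, which contains the range of $L$. The center subspace then has one more dimension, and we restrict the center manifold to the level $w(d)=0$.

In both cases we get a four-dimensional manifold with coordinates $A_j=\int\rho w\phi_j$ and $B_j=\int\rho p\phi_j=A_j'$. Its tangent space at $0$ is invariant under the linearized equation. By continuity in $\lambda$, it is the spectral subspace of the modes $\phi_0,\phi_1$. This proves (3).

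Multiplying the momentum equation by $\phi_j$ gives
\[
\frac d{dx}\Big(B_j+\int_0^d\rho\,Q^1(\nabla w)\phi_j\,dz\Big)=\nu_jA_j+\int_0^d\rho\,Q^2(\nabla w)\phi_j'\,dz,
\]
where $Q=(Q^1,Q^2)$. For $j=1$, the coefficient of $A_1^2$ on the right is $-\frac32\beta$. The integral on the left contributes to this monomial only through $(A_1B_1)'=\eps^2A_1^2+B_1^2+\cdots$. This proves (1).

Finally, the flow force $\mathcal H=\int_0^d\rho(p\ell_p-\ell+\lambda wq)\,dz$ has derivative $-[p\sigma]_0^d=0$. Its quadratic part is $\frac12\int\rho(p^2-q^2+2\lambda wq)$, which proves (2). \qed

\subsection{Proof of Lemma~\ref{lem:scaled}}

By the choice of $\gamma$, the expansion of $\Gamma'-i\omega\Gamma$ starts with quadratic terms and contains no term $A_1^2$. In the variables $(A_1,B_1,\Gamma)$, the quadratic part of $\mathcal H$ is $\frac12(B_1^2-\eps^2A_1^2+|\Gamma|^2)$. The coefficient of $A_1^2B_1$ in the identity $\mathcal H'=0$ shows that the coefficient of $A_1^3$ in $\mathcal H$ is $b/3+\OO(\eps^2)$.

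We put $H=b^2\eps^{-6}\mathcal H$. Under the scaling, a factor $B_1$ or $\Gamma$ carries one more power of $\eps$ than a factor $A_1$. The bounds on $D_Yg_j$ therefore follow from Taylor's formula. The last bound holds because $F_1$ has no term $A_1B_1$, by reversibility. \qed

\subsection{Proof of Proposition~\ref{prop:unstable}}

Let $u_1$ be the even solution of $\ddot y-y+2u_0y=0$ with $\dot u_0\dot u_1-\ddot u_0u_1=1$. Both $u_1$ and $\dot u_1$ are $\OO(e^{|t|})$. As in \cite{BGP}, we use the right inverse
\[
\mathcal G[F](t)=u_1(t)\int_{-\infty}^t\dot u_0F\,ds-\dot u_0(t)\int_0^tu_1F\,ds,
\]
whose derivative vanishes at $t=0$. If $F=\OO(e^{2t})$ for $t\le1$, then $\mathcal G[F]$ and its derivative are $\OO(e^t)$. We write $u=u_0+y$ and solve
\[
y=\mathcal G[-y^2+\eps g_1],\qquad \zeta(t)=\eps\int_{-\infty}^te^{i\Omega(t-s)}g_2\,ds .
\]
In the norm $\sup_{t\le1}e^{-t}|(y,\dot y,\zeta)|$, the right-hand side is a contraction on a ball of radius $\OO(\eps)$, and it is continuous in $\eps$. The second equation then gives $\zeta=\OO(\eps e^{2t})$. Hence $\eps g_1=\OO(\eps^2e^{2t})$, and the first equation gives $y,\dot y=\OO(\eps^2e^t)$. The sign of $v^\uns$ follows, because $\dot v^\uns<0$ near $t=0$.

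On $\{H=0,\ |Y|\le3\}$, the equality $u=0$ implies $Y=0$, and $u>0$ implies $|Y|\le2$. So the solution exists for all $t$ and satisfies $|Y^\uns|\le2$.

Now let $X$ be any nonzero small solution that tends to zero at $-\infty$. Then $\mathcal H=0$, so
\[
A_0^2+B_0^2+B_1^2\lesssim\eps^2A_1^2+|A_1|^3 .
\]
Thus $\alpha=bA_1$ never vanishes, and $\alpha''=\eps^2\alpha-\kappa(x)\alpha^2$ with $\frac12\le\kappa\le2$. If $\alpha<0$, then $\alpha$ is strictly concave and bounded on $\R$, which is impossible. Hence $\alpha>0$. Near $-\infty$ we have $\alpha''\ge\frac12\eps^2\alpha$, so $X$ decays exponentially. It therefore lies on the branch $\alpha>0$ of the one-dimensional unstable manifold. \qed

\section{The passage near the saddle-center}\label{sec:passage}

\subsection{Proof of Proposition~\ref{prop:passage}}

Let $r=|\xi|$, and let $T\le\infty$ be the first positive zero of $v$. In the coordinates $y_\pm=\frac12(u\pm v)$ we have
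\[
\dot y_\pm=\pm y_\pm\mp\tfrac12(u^2-\eps g_1),\qquad H=-2y_+y_-+\tfrac12|\zeta|^2+H_3,\qquad |DH_3|\lesssim|Y|^2 .
\]

\emph{Step 1: decay up to time $T$.} In a small fixed ball around the origin, $H=0$ gives
\begin{equation}\label{eq:cone}
v^2+|\zeta|^2=u^2(1+\OO(|Y|)).
\end{equation}
Fix $t_0$ such that $(u_0,\dot u_0,0)(t_0)$ lies well inside this ball. Gronwall estimates are uniform in $\Omega$, because the rotation is an isometry. So for small $\eps$ and $r$, the solution $Y$ is close to $(u_0,\dot u_0,0)$ on $[0,t_0]$, and $T>t_0$.

On $[t_0,T)$ the function $u$ decreases. By \eqref{eq:cone} it stays positive, $Y$ stays in the ball, and $|Y|\asymp u\asymp y_-$. Hence $\dot y_-=-y_-+\OO(y_-^2)$, and
\begin{equation}\label{eq:decay}
|Y(t)|\asymp y_-(t)\asymp e^{-t}\qquad(0\le t<T).
\end{equation}

\emph{Step 2: comparison with $Y^\sta$.} Let $\Delta=Y-Y^\sta$. On $[0,T)$ we have
\begin{equation}\label{eq:diffode}
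\frac d{dt}\Delta y_-=-\Delta y_-+\OO(e^{-t}|\Delta|),\qquad \frac d{dt}\big(e^{-i\Omega t}\Delta\zeta\big)=\OO(\eps e^{-t}|\Delta|).
\end{equation}
The expanding component is controlled by the first integral. Indeed, $H(Y)=H(Y^\sta)$ gives
\[
2y_-\Delta y_+=-2y_+^\sta\Delta y_-+\tfrac12\big(|\zeta|^2-|\zeta^\sta|^2\big)+\OO(e^{-2t}|\Delta|).
\]
Here $y_+^\sta=\OO(e^{-2t})$, since it is a bounded solution of $\dot y_+=y_++\OO(e^{-2t})$. Dividing by $y_-$ and using \eqref{eq:decay}, we obtain
\[
|\Delta y_+|\lesssim|\Delta\zeta|+e^{-t}|\Delta|.
\]
So $|\Delta|\lesssim|\Delta y_-|+|\Delta\zeta|$ after a fixed time $t_1$. Before that time $|\Delta|\lesssim r$, by Gronwall's inequality. Since $e^{-t}$ is integrable, \eqref{eq:diffode} now yields
\[
|\Delta|\lesssim r,\qquad \Delta\zeta=e^{i\Omega t}\xi+\OO(\eps r)\qquad(0\le t<T).
\]

\emph{Step 3: the time $T$.} We have $r\lesssim|\Delta\zeta|\lesssim e^{-t}$ on $[0,T)$, so $T$ is finite. The zero is simple, since $\dot v(T)=u+\OO(u^2)>0$. Hence $T$ is continuous in $(\xi,\eps)$.

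By \eqref{eq:cone} and \eqref{eq:decay}, $|\zeta(T)|\asymp e^{-T}$. Therefore $\zeta^\sta(T)=\OO(\eps|\zeta(T)|)$, and the first formula in \eqref{eq:return} follows. It implies $2y_-(T)=u(T)=r(1+o(1))$. On the other hand, by dominated convergence,
\[
e^Ty_-(T)=y_-(0)+\frac12\int_0^Te^t(u^2-\eps g_1)\,dt\longrightarrow\lim_{t\to\infty}\tfrac12e^t(u_0-\dot u_0)=6
\]
as $(\xi,\eps)\to0$. This proves \eqref{eq:time} for $T$.

\emph{Step 4: the second half of the loop.} The map $\Pi:\xi\mapsto\zeta(T)$, with $\Pi(0)=0$, is continuous on a fixed disc $|\xi|\le r_1$. Since $T$ is real and continuous on the boundary circle, $\Pi$ has winding number one there. Its image therefore contains the disc of radius $r_1/2$.

Let $r\le r_0:=r_1/4$. Choose $\tilde\xi$ with $\Pi(\tilde\xi)=\overline{\zeta(T)}$, let $\tilde Y$ be the corresponding solution, and put $T'=T(\tilde\xi)$. A small point with $v=0$, $H=0$ and $u>0$ is determined by $\zeta$. Indeed, $u$ lies in $[|\zeta|/2,2|\zeta|]$, and $\partial_uH<0$ there. Thus $\tilde Y(T')=\Psi Y(T)$, and reversibility gives $Y(T+s)=\Psi\tilde Y(T'-s)$. In particular, $\xi'=\xi_1+\overline{\tilde\xi}$. The remaining assertions follow from Steps 1--3 applied to $\tilde Y$. \qed

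\subsection{Proof of Theorem~\ref{thm:rounds}}

Let $\xi_1,\xi_2,\dots$ be the labels of the successive intersections of $Y^\uns$ with $\Sigma$, as long as Proposition~\ref{prop:passage} applies. Put
\[
y_n=\xi_n/\xi_1,\qquad \psi_n=\Omega\,T(\xi_n),\qquad \theta_n=\Omega\,(T+T')(\xi_n).
\]
Then $y_1=1$, $\psi_1=\psi$, and
\begin{equation}\label{eq:recursion}
y_{n+1}=1+e^{i\theta_n}y_n(1+\OO(\eps)).
\end{equation}
All terms are continuous in $\eps$. If $\zeta^\uns$ is real at a zero of $v^\uns$, then $Y^\uns$ is a symmetric homoclinic orbit. Recall that $\xi_1$ is imaginary and that $\Ip\zeta^\sta(0)=-\xi_1/2i$. We therefore get such an orbit
\begin{align}
&\text{with $2n$ humps if}\quad \psi_n+\arg y_n+\tfrac\pi2+\OO(\eps)\in\pi\mathbb Z,\label{eq:even}\\
&\text{with $2n+1$ humps if}\quad \Rp y_{n+1}=\tfrac12,\label{eq:odd}
\end{align}
where the term $\OO(\eps)$ is the argument of the error factor in \eqref{eq:return}. Item (1) follows from \eqref{eq:even} with $n=1$.

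For item (2) we construct compact intervals $J\supset J_1\supset J_2\supset\cdots$ with the following property. On $J_n$ we have $0.9\le|y_j|\le1.1$ and $\Rp y_j>0$ for all $j\le n$, and the range of $\theta_n$ has length at least $4\pi$. Since $\theta_1\ge\psi$ is unbounded, we can choose $J_1$ so that $\theta_1(J_1)$ has length exactly $4\pi$.

Suppose that $J_n$ is given. By \eqref{eq:recursion}, the argument of $y_{n+1}-1$ varies by more than $2\pi$ on $J_n$. So $y_{n+1}-1$ takes a positive value and a negative value. At these points $y_{n+1}\ge1.8$ and $|y_{n+1}|\le0.2$, respectively. Hence \eqref{eq:odd} holds somewhere in $J_n$.

There is also an interval $J_{n+1}\subset J_n$ which $|y_{n+1}|$ maps onto $[0.9,1.1]$. On it,
\[
2\Rp y_{n+1}=1+|y_{n+1}|^2-|y_{n+1}-1|^2>0 .
\]
By \eqref{eq:time}, both $\theta_{n+1}$ and $2\psi_{n+1}$ have the form
\[
\theta_1-2\Omega\big(\log|y_{n+1}|+o(1)\big),
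\]
with $o(1)$ uniform in $n$. The range of $\theta_1$ has length at most $4\pi$, while $\Omega$ is large and $\log|y_{n+1}|$ takes the values $\log0.9<0$ and $\log1.1>0$. So both functions vary by more than $10\pi$ on $J_{n+1}$ if $\eps_0$ is small. This completes the induction, and it shows that \eqref{eq:even} holds with $n+1$ somewhere in $J_{n+1}$.

The description of these orbits follows from Propositions~\ref{prop:unstable} and~\ref{prop:passage}, because $|\xi_j|\asymp|\xi_1|$ up to the point of symmetry. For the last assertion, note that $\psi\to\infty$ at the left endpoint of every component of $\{\xi_1\ne0\}\cap(0,\bar\eps]$, for every small $\bar\eps$. \qed

\section{The inner equation}\label{sec:inner}

Here we prove Theorem~\ref{thm:inner}. The same estimates are needed for $\eps>0$ in Section~\ref{sec:difference}, so we treat both cases together.

\subsection{Weighted convolutions}

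For $\eps>0$, functions are defined on the strip $\mathcal S=\{|\Ip k|\le\eps/2\}$. We let $\one$ be the indicator function of $|\Rp k|\le\omega$, and put $a=\pi/\eps-K$. Here $K\ge0$ is a constant, and we always assume $\eps K\le0.1$, so that $a\ge3/\eps$.

For $\eps=0$, functions vanish on $k\le0$ and are estimated only for $0<k\le\omega$. We let $\one$ be the indicator function of $(0,\omega)$, and put $a=-K$.

In both cases we define
\[
h(k)=\min(|\Rp k|,\omega),\qquad m_j=(\eps+h)^je^{-ah},\qquad \chi=\frac1{\eps+\omega-h},\qquad \mu=\one\chi m_{5/2}.
\]
In this section the constants do not depend on $K$, nor on the parameters $\eta,R,k_0$ introduced below.

\begin{lemma}\label{lem:conv}
\begin{enumerate}
\item For $i,j>0$ we have $(\one\chi m_i)*(\chi m_j)\lesssim m_{i+j+1}$. If $0\le k\le\omega/2$, the part of the integral outside $[0,k]$ is $\OO(\eps m_{i+j}(k))$.
\item Let $|k_l|\le\omega$ and $k=k_1+\dots+k_j\in(0,\omega]$, with $j\ge2$. Put $D=\sum|k_l|-k$. Then
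\[
\prod_l(\chi m_1)(k_l)\le(1+D/\eps)^je^{-aD}e^{-ak}.
\]
\end{enumerate}
For $\eps=0$ only $D=0$ occurs, and $D/\eps$ is read as $0$.
\end{lemma}

\begin{proof}
For (1) we may assume $k\ge0$. Let $s$ be the integration variable, and put $s_1=|s|$, $s_2=h(k-s)$ and $D=s_1+s_2-h(k)\ge0$. The exponential factor in the integrand is $e^{-aD}e^{-ah(k)}$, and $e^{-aD/2}$ absorbs any power of $1+D/\eps$. We have
\begin{equation}\label{eq:pair}
\eps+s_2\le\eps+\omega-s_1+D\le(\eps+\omega-s_1)(1+D/\eps),
\end{equation}
and the same holds with $s_1$ and $s_2$ exchanged.

If $k\ge\omega/2$, the integrand is therefore at most $C(\eps+s_1)^{i-1}(\eps+s_2)^{j-1}e^{-ah(k)}$. Its integral is $\OO(e^{-ah(k)})$, because $s_1+s_2\ge\omega/2$.

If $k\le\omega/2$, each factor $\chi$ is $\OO(1+D/\eps)$, and $\eps+s_l\le(\eps+k)(1+D/\eps)$. So the integrand is at most $Cm_{i+j}(k)e^{-aD/2}$. Since $D\ge\operatorname{dist}(s,[0,k])$, both claims follow.

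For (2), the argument of \eqref{eq:pair} gives $(\eps+|k_{l+1}|)\chi(k_l)\le1+D/\eps$, with indices taken modulo $j$. We multiply these inequalities.
\end{proof}

\subsection{The contraction mapping}

Put $W_*=\one\hat A_*e_1$ and
\[
\FF[V]=G\,\QQ[W_*+V]-W_* .
\]
The linear part of $\FF$ is not small near $k=0$, so we need a norm adapted to it. Let $e=e_1(0)=(0,\phi_1')$, and define a projection on $E$ by
\[
PV=\frac1\beta\Big(\int_0^d\rho\,(\phi_1')^2V^2\,dz\Big)e,\qquad V=(V^1,V^2).
\]
The formula for $Q_2$ gives
\begin{equation}\label{eq:P}
-e\,\Lambda_1(0)Q_2(e,V)=b\,PV .
\end{equation}
We use the equivalent norm $|V|=\|PV\|_\infty+\|V-PV\|_\infty$ on $E$. Then $|PV|\le|V|$.

\begin{lemma}\label{lem:contract}
There are $\eta,R,K>0$ such that the following holds for small $\eps\ge0$. Let $|V|,|\tilde V|\le\eta\mu$ and $|V-\tilde V|\le\varrho\mu$. Then, on the set $I=\{R\eps<h<\omega-\eps\}$,
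\[
|\FF[0]|\le\tfrac1{12}\eta\mu,\qquad |\FF[V]-\FF[\tilde V]|\le\tfrac56\varrho\mu .
\]
Moreover, the $j$-th term of $\QQ[W_*+V]$ is everywhere $\OO(2^{-j}m_3)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:G}, on $I$ we have
\[
\|G\|\lesssim\frac\chi{(\eps+h)^2},\qquad \Big\|G+\frac{e_1\Lambda_1}{k^2+\eps^2}\Big\|\lesssim\chi .
\]
By \eqref{eq:Ahat},
\begin{equation}\label{eq:Wstar}
\one|b\hat A_*|\le(6h+C\eps)e^{-(a+K)h},\qquad |W_*|\lesssim m_1e^{-Kh}\lesssim K^{-1/6}m_{5/6}.
\end{equation}

\emph{Terms of degree at least three.} Put $\kappa=\eta+K^{-1/6}$, so that $|W_*+V|\lesssim\kappa\one\chi m_{5/6}$. By repeated use of Lemma~\ref{lem:conv}, the $j$-th term of $\QQ[W_*+V]$ is at most $(C\kappa)^jm_{9/2}$ for $j\ge3$. The quadratic term is $\OO(m_3)$, so the last assertion holds for small $\kappa$. The same estimate shows that these terms contribute $\OO(K^{-1/2}\mu)$ to $\FF[0]$, and $\OO(\kappa^2\varrho\mu)$ to $\FF[V]-\FF[\tilde V]$.

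\emph{The quadratic part of $\FF[0]$.} Lemma~\ref{lem:conv} with $K=0$ gives $\QQ_2(W_*,W_*)=\OO(m_3e^{-Kh})$. A direct computation gives
\[
-\Lambda_1(k)Q_2\big(e_1(k-s),e_1(s)\big)=b+\OO(|k|^2+|s||k-s|).
\]
Hence $-\Lambda_1\QQ_2(W_*,W_*)=b\hat A_**\hat A_*+\OO(m_5e^{-Kh})$. The error includes the effect of the cutoff $\one$, which is $\OO(e^{-\pi\omega/\eps})$ for $\eps>0$ and zero for $\eps=0$. By \eqref{eq:Ahat},
\[
G\,\QQ_2(W_*,W_*)-W_*=\OO(\chi m_3e^{-Kh})=\OO(K^{-1/2}\mu).
\]
Altogether, $|\FF[0]|\lesssim K^{-1/2}\mu$.

\emph{The quadratic part of the difference.} The terms that are quadratic in $V,\tilde V$ contribute $\OO(\eta\varrho\chi m_4)=\OO(\eta\varrho\mu)$. With $Z=V-\tilde V$, it remains to bound
\[
\mathcal LZ=G\big[\QQ_2(W_*,Z)+\QQ_2(Z,W_*)\big].
\]
Fix $k_0\in(0,\omega/2)$. For $h\ge k_0$, \eqref{eq:Wstar} gives
\[
|\mathcal LZ|\lesssim K^{-1/6}\varrho\chi m_{7/3}\lesssim(Kk_0)^{-1/6}\varrho\mu .
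\]
For $R\eps<h<k_0$ we replace $G$ by $-e\Lambda_1(0)/(k^2+\eps^2)$, and $W_*$ by $\one\hat A_*e$. The error is $\OO(\varrho m_{7/2})=\OO(k_0\varrho\mu)$. By \eqref{eq:P}, what remains is $(k^2+\eps^2)^{-1}$ times the sum of two convolutions of $\one b\hat A_*$ with $PZ$.

We have $|k^2+\eps^2|\ge h^2$, and $\chi$ is increasing in $h$. By \eqref{eq:Wstar} and Lemma~\ref{lem:conv}, this main term is at most
\[
\frac{2\varrho\,\chi e^{-ah}}{h^2}\int_0^h(6s+C\eps)(\eps+h-s)^{5/2}ds+\frac{C\varrho\,\eps\, m_{7/2}}{h^2}\le\Big(\frac{16}{21}+\frac CR\Big)\varrho\mu ,
\]
because $12\int_0^1s(1-s)^{5/2}ds=\frac{16}{21}$.

The Lipschitz constant is therefore at most
\[
\tfrac{16}{21}+C\big(R^{-1}+k_0+\eta+(Kk_0)^{-1/6}\big).
\]
Since $\frac{16}{21}<\frac56$, it suffices to choose $R$ large, $k_0$ and $\eta$ small, and then $K$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inner}]
For $\eps=0$ we have $I=(0,\omega_0)$. So $\FF$ is a contraction of the ball
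\[
\mathcal B=\{V:(0,\omega_0)\to E\text{ measurable},\ |V|\le\eta\mu\}.
\]
Let $V^\inn$ be its fixed point, and put $W^\inn=W_*+V^\inn$. By Lemma~\ref{lem:conv}(2), the integrand of each term of $\QQ[W^\inn](k)$ is bounded uniformly in $k\in(0,\omega_0]$. Translation is continuous for convergence in measure, so each term is continuous in $k$. The series converges uniformly by Lemma~\ref{lem:contract}.
\end{proof}

\section{The difference between the invariant manifolds}\label{sec:difference}

Here we prove \eqref{eq:split}. The constants $\eta$ and $K$ are now fixed. We are still free to increase $R$, and the constants below do not depend on it.

\subsection{An auxiliary function}

Let $\vartheta(x)$ be smooth, equal to $1$ for $x\le-1$ and to $0$ for $x\ge1$. Define
\[
w=\vartheta w^\uns+(1-\vartheta)w^\sta,\qquad W=\widehat{\nabla w}.
\]
By Proposition~\ref{prop:unstable}, $X^\uns-(0,0,A_*,A_*')=\OO(\eps^4e^{\eps x})$ for $x\le1$. By \eqref{eq:reduced}, the first two derivatives of this difference satisfy the same bound. Proposition~\ref{prop:reduce} then gives
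\[
\|\partial_x^n\nabla(w-A_*\phi_1)\|_E\lesssim\eps^4e^{-\eps|x|},\qquad n=0,1,2 .
\]
Hence $W$ is holomorphic for $|\Ip k|<\eps$, and
\begin{equation}\label{eq:apriori}
|W-W_*|\lesssim\frac{\eps^3}{1+|k|^2}\qquad\text{on }\mathcal S .
\end{equation}
In particular, $W$ and $W_*$ have $L^1$ norms $\OO(\eps^2)$ on each horizontal line in $\mathcal S$.

At $x=0$ we have $X^\uns-X^\sta=(0,\delta,0,0)$, and both solutions are $\OO(\eps^2)$. By Gronwall's inequality, for $|x|\le1$,
\begin{equation}\label{eq:Delta}
\Delta:=w^\uns-w^\sta=\frac\delta\omega\sin(\omega x)\,\phi_0+\OO(\eps^2|\delta|)\qquad\text{in }W^{1,\infty}.
\end{equation}
The weak form of \eqref{eq:euler} says that
\[
\mathcal W[w](\varphi)=\iint\rho\big[\nabla\ell(\nabla w)\cdot\nabla\varphi-\lambda(w\varphi)_z\big]dx\,dz
\]
vanishes for test functions $\varphi$ with values in $\mathcal V$. For the glued function, we subtract $\mathcal W[w^\uns](\vartheta\varphi)=0$ and $\mathcal W[w^\sta]((1-\vartheta)\varphi)=0$, and obtain
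\begin{equation}\label{eq:residual}
\mathcal W[w](\varphi)=\iint\rho\,\vartheta'\,(\Delta\,\varphi_x-\Delta_x\varphi)+\iint_{|x|\le1}\OO(\eps^2|\delta|)\cdot(\varphi,\nabla\varphi).
\end{equation}
Since $\varphi=\int_0^z\varphi_z$, the right-hand side can be written as $-\iint\rho\,S\cdot\nabla\varphi$, where $S=\OO(|\delta|)$ is supported in $|x|\le1$.

We take $\varphi=e^{-ikx}\varphi_1(z)$ with $\varphi_1\in\mathcal V$ and $k\in\mathcal S\setminus\{\pm\omega\}$, and compare with \eqref{eq:linear}. This gives
\begin{equation}\label{eq:Weq}
W=G\big(\QQ[W]+\hat S\big),\qquad |\hat S|\lesssim|\delta| .
\end{equation}
Next we take $\varphi=e^{-i\omega x}\phi_0$. The linear part of $\mathcal W[w]$ then vanishes. By \eqref{eq:Delta}, the leading term in \eqref{eq:residual} is $-\delta\int\vartheta'=\delta$. Therefore
\begin{equation}\label{eq:solv}
\delta\,(1+\OO(\eps^2))=2\pi\,\Lambda_0(\omega)\,\QQ[W](\omega).
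\end{equation}

\subsection{Exponentially small estimates}

\begin{lemma}\label{lem:exp}
For small $\eps>0$ we can write $W=W_*+V+Z$ on $\mathcal S$, with $|V|\le\eta\mu$ and $|Z|\lesssim\eps^{-1}e^{-a\omega}$. Moreover,
\[
|\delta|\lesssim e^{-a\omega},\qquad \QQ[W]=\QQ[W_*+V]+\OO(\eps e^{-a\omega}).
\]
\end{lemma}

\begin{proof}
Let $\tau=\sup_{\mathcal S}(|W-W_*|-\eta\mu)_+$, which is finite by \eqref{eq:apriori}. Let $V$ be the radial projection of $W-W_*$ onto the ball of radius $\eta\mu$, and let $Z$ be the remainder. Then $|Z|\le\tau$, and both $|V|$ and $|Z|$ are at most $|W-W_*|$.

Each term of $\QQ[W]-\QQ[W_*+V]$ contains a factor $Z$. We bound one such factor by $\tau$, and the other factors in $L^1$. This gives
\[
\QQ[W]=\QQ[W_*+V]+\OO(\eps^2\tau).
\]
Put $M=e^{-a\omega}+\eps^2\tau$. Lemma~\ref{lem:contract} and \eqref{eq:solv} give $|\delta|\lesssim M$. By \eqref{eq:Weq} and Lemma~\ref{lem:contract},
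\begin{equation}\label{eq:onI}
|W-W_*|\le\tfrac{11}{12}\eta\mu+C\|G\|M\qquad\text{on }I .
\end{equation}
We now estimate the excess $|W-W_*|-\eta\mu$ in four regions.
\begin{itemize}
\item For $h\le R\eps$ we have $\mu\ge c_R\eps^{5/2}$ with $c_R>0$. By \eqref{eq:apriori}, the excess is negative for small $\eps$.
\item For $R\eps<h\le\omega/2$ we have $\|G\|\lesssim(R\eps)^{-2}$ and $\eps^{-2}e^{-a\omega}=o(\mu)$. By \eqref{eq:onI}, the excess is at most $CR^{-2}\tau$.
\item For $\omega/2<h<\omega-\eps$ we have $\|G\|\lesssim1/\eps$. The excess is at most $CM/\eps$.
\item For $h\ge\omega-\eps$, each of $W_*$, $\QQ[W]$ and $\hat S$ is $\OO(M)$. By \eqref{eq:Weq} and Lemma~\ref{lem:G}, $|W|\lesssim M/\eps$ outside the discs $|k\mp\omega|<\eps/2$. By the maximum principle, the same bound holds inside them.
\end{itemize}
Thus $\tau\le C(R^{-2}+\eps)\tau+C\eps^{-1}e^{-a\omega}$. For large $R$ and small $\eps$ we conclude that $\tau\lesssim\eps^{-1}e^{-a\omega}$, and the lemma follows.
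\end{proof}

\subsection{Matching with the inner solution}

We mark the objects of Section~\ref{sec:inner} at $\eps=0$ with a superscript $0$. For two families of functions on $(0,\omega_0)$, we write $U_\eps\approx\tilde U_\eps$ if $U_\eps(k)-\tilde U_\eps(k)\to0$ in $E$ for each $k$.

Put $V_\eps=e^{\pi k/\eps}V$. Since $e^{\pi k/\eps}\mu\to\mu^0$ pointwise on $(0,\omega_0)$, there is a family $U_\eps\in\mathcal B$ with $U_\eps\approx V_\eps$. We claim that every such family satisfies
\begin{equation}\label{eq:claim}
\FF^0[U_\eps]\approx V_\eps .
\end{equation}
Fix $k\in(0,\omega_0)$. By \eqref{eq:Weq} and Lemma~\ref{lem:exp},
\[
V_\eps(k)=e^{\pi k/\eps}\FF[V](k)+o(1).
\]
Both $G(k)$ and $e^{\pi k/\eps}W_*(k)$ converge to their counterparts at $\eps=0$. So it suffices to show that
\begin{equation}\label{eq:Qconv}
e^{\pi k/\eps}\QQ[W_*+V](k)-\QQ[W_*^0+U_\eps](k)\longrightarrow0 .
\end{equation}
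By Lemma~\ref{lem:contract} we may treat each $\QQ_j$ separately. We distribute the factor $e^{\pi k/\eps}=\prod e^{\pi k_l/\eps}$ over its arguments. By Lemma~\ref{lem:conv}(2), both integrands are uniformly bounded, and the first one tends to zero wherever some $k_l<0$. Where all $k_l>0$, their difference tends to zero. Dominated convergence gives \eqref{eq:Qconv}, and hence \eqref{eq:claim}.

Since $\FF^0[U_\eps]\in\mathcal B$, we can iterate \eqref{eq:claim}. We get $(\FF^0)^n[U_\eps]\approx V_\eps$ for every $n$. On the other hand,
\[
\big|(\FF^0)^n[U_\eps]-V^\inn\big|\le2\eta\,(5/6)^n\mu^0 .
\]
Therefore $V_\eps\to V^\inn$ pointwise on $(0,\omega_0)$.

Finally, we repeat the convergence argument at $k=\omega$. Lemma~\ref{lem:conv}(2) still bounds the integrands. Since $\omega\to\omega_0$, they converge in measure. Thus
\[
e^{\pi\omega/\eps}\QQ[W_*+V](\omega)\longrightarrow\QQ[W^\inn](\omega_0).
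\]
By Lemma~\ref{lem:exp} and \eqref{eq:solv}, $e^{\pi\omega/\eps}\delta\to\Theta$. Since $\omega=\omega_0+\OO(\eps^2)$, this completes the proof of Theorem~\ref{thm:split}. \qed

\appendix

\section{Proof of Lemma~\ref{lem:G}}\label{app:G}

Problem \eqref{eq:linear} is equivalent to the system
\begin{equation}\label{eq:ode}
y'=\sigma/\rho+\lambda y-f^2,\qquad \sigma'=\rho\,(k^2y-ikf^1-\lambda y'),
\end{equation}
with $y(0)=0$, and with $\sigma(d)=0$ or $y(d)=0$. Taking $\varphi=\phi_j$ in \eqref{eq:linear} gives $\int\rho y\phi_j=-\Lambda_jf/(k^2+\nu_j)$. So the operator in the lemma is $f\mapsto(iky_\perp,y_\perp')$, where $y_\perp$ is the part of $y$ orthogonal to $\phi_0$ and $\phi_1$. Let $\|f\|_\infty=1$.

Suppose first that $k$ is bounded and close to $\R$. Since $\nu_2>0$, the problem is coercive on the orthogonal complement of $\phi_0,\phi_1$. Hence $y_\perp$ is holomorphic and bounded in $H^1$. It solves \eqref{eq:ode} with an additional bounded term in the second equation. The corresponding $\sigma$ is therefore bounded in $H^1$, and the first equation bounds $y_\perp'$ in $L^\infty$.

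For large $|k|$ the two explicit terms in the lemma are bounded, so it suffices to bound $G$. We test \eqref{eq:linear} with $\Xi\bar y$, where $\Xi=e^{-\kappa|k||z-z_0|}$ and $\kappa>0$ is small. The terms that contain $\Xi'$ or $\lambda$ can be absorbed, and we obtain
\[
\int\Xi\,(|y'|^2+|ky|^2)\lesssim\int\Xi\,|f|^2\lesssim\frac1{|k|}.
\]
So $y'$ and $ky$ have bounded mean squares on every interval of length $1/|k|$. It follows that $ky$ is bounded. By \eqref{eq:ode}, on each such interval $\sigma$ has bounded mean and bounded variation. Hence $\sigma$ is bounded, and so is $y'$. \qed

\section{Proof of Theorem~\ref{thm:generic}}\label{app:generic}

\subsection{Analytic dependence on the stratification}\label{app:analytic}

We consider two kinds of families: segments $(1-s)\rho+s\tilde\rho$ of stratifications, and layered fluids with parameters $(d_j,\rho_j)$. In the second case we map each layer affinely onto a fixed interval.

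We solve \eqref{eq:ode} by shooting from the top. Let $\DD(k^2,\lambda)$ be the value $y(0)$ of the homogeneous solution with $(y,\sigma)(d)=(1,0)$ in case (F), or $(0,1)$ in case (L). Then $\DD$ and $\DD G$ are entire in $(k,\lambda)$ and holomorphic in the parameters. For real parameters, the zeros of $\DD$ in $k^2$ are the numbers $-\nu_j$. They are simple, and $\lambda_1$ is a simple zero of $\DD(0,\cdot)$. Hence $\lambda_1,\omega_0,\phi_1,\beta_0$ are holomorphic near real parameter values. So is
\[
\tilde G(t)=(1-t)\Big[G(k)+\frac{e_1(k)\Lambda_1(k)}{k^2}\Big]_{k=\omega_0t},\qquad 0\le t\le1 .
\]

For $\eps=0$, the constants in Section~\ref{sec:inner} depend only on bounds for
\begin{equation}\label{eq:data}
\omega_0^{\pm1},\quad\beta_0^{\pm1},\quad\phi_1,\quad\phi_1',\quad\rho\phi_1,\quad\rho\phi_1',\quad\tilde G .
\end{equation}
The proofs do not use that these data are real. They apply, locally uniformly, to nearby complex parameters with $\beta_0\ne0$, with convolutions taken along the segment $[0,\omega_0]$. The iterates are holomorphic in the parameters, and therefore so is $W^\inn(\omega_0t)$. By Vitali's theorem, the limit
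\[
\mathcal R=\lim_{t\to1}\big[(k^2-\omega_0^2)W^\inn(k)\big]_{k=\omega_0t}
\]
is locally uniform and holomorphic. For real parameters, Lemma~\ref{lem:G} gives $\mathcal R=-\Theta\,e_0(\omega_0)/2\pi$.

Suppose that $\beta_0\ne0$ and $\Theta\ne0$ at one point of a compact segment of real parameters. A small complex neighborhood of the segment remains connected when the zeros of $\beta_0$ are removed. So the zeros of $\mathcal R$ are isolated in what remains. We conclude:
\begin{equation}\label{eq:segment}
\beta_0\ne0\text{ and }\Theta\ne0\text{ at all but countably many points of the segment.}
\end{equation}

\subsection{A heavy bottom layer}

We now find one fluid with $n$ layers for which $\beta_0\neq0$ and $\Theta\ne0$.

First consider the upper $n-1$ layers as a fluid over a flat bed. Let $\DD^+$ be its determinant, let $\lambda_+$ be the first positive zero of $\DD^+(0,\cdot)$, and let $\phi_+$ be the corresponding normalized mode. We choose these layers so that $\beta_+=\int\rho(\phi_+')^3\neq0$. This holds for one layer in case (F), and for two layers with $\rho_2d_3^2\ne\rho_3d_2^2$ in case (L). It persists when a layer is subdivided by small density jumps.

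Now add a bottom layer with thickness $d_1>1/\lambda_+$ and density $\rho_1=\rho_2/r$. In terms of $\varpi=\sigma/\rho$, the parameter $r$ enters \eqref{eq:ode} only through the interface condition
\[
\varpi(d_1-)=r\,\varpi(d_1+).
\]
Thus $\DD$ and $\DD G$ are holomorphic at $r=0$, where
\[
\DD=\DD^+\cdot\big(\cosh kd_1-\lambda k^{-1}\sinh kd_1\big).
\]
At $r=0$, the first two positive zeros of $\DD(0,\cdot)$ are $1/d_1$ and $\lambda_+$. The zeros $k^2\ge0$ of $\DD(\cdot,\lambda_+)$ are $0$ and $\omega_+^2$, where
\[
\omega_+\coth(\omega_+d_1)=\lambda_+ .
\]
All these zeros are simple. Hence $\lambda_1$ and $\omega_0$ extend holomorphically to $r=0$, with values $\lambda_+$ and $\omega_+$.

In the bottom layer $\phi_1=\OO(r)$. So all the data \eqref{eq:data} extend holomorphically as well, and $\beta_0=\beta_+$ at $r=0$. For $\tilde G$ we use that its pole at $k=0$ cancels for $r>0$, and hence for all small $r$. Consequently, $W^\inn$ and $\mathcal R$ are holomorphic near $r=0$.

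Let $r=0$ and $0<k<\omega_+$. If $f$ vanishes in the bottom layer, then so does $G(k)f$, and in the upper layers $G(k)$ acts as the operator of the upper fluid. By induction over the iterates, $W^\inn$ vanishes in the bottom layer. In the upper layers it does not depend on $d_1$, except through its interval of definition.

Let $\varpi_+(k)$ be the value $\varpi(d_1+)$ for the solution of \eqref{eq:ode} with $f=\QQ[W^\inn](k)$, still at $r=0$. This function is continuous and independent of $d_1$. By Theorem~\ref{thm:inner},
\[
\varpi_+(k)=\frac{4k}{\beta_+}\phi_+'(d_1+)+\OO(k^{5/2})\qquad(k\to0).
\]
Here $\phi_+'(d_1+)\ne0$, because $\phi_+$ vanishes at the bed of the upper fluid. So $\varpi_+\ne0$ on some interval $(0,k_1]$. Since $\omega_+\to0$ as $d_1\downarrow1/\lambda_+$, we can fix $d_1$ with $\omega_+<k_1$.

For small $r$ we have $W^\inn=\OO(r)$ in the bottom layer. As $Q$ acts pointwise in $z$, it follows that $\QQ[W^\inn]=\OO(r^2)$ there. Write $W^\inn=(iky,y')$, with $k=\omega_0t$ and $t\in(0,1)$ fixed. Solving \eqref{eq:ode} in the bottom layer, we find
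\[
(k\coth kd_1-\lambda_1)\,y(d_1)=r\,\varpi_+(\omega_+t)+\OO(r^2).
\]
So at $r=0$ we have $y(d_1)=0$ and
\[
\partial_r\,y(d_1)=\frac{\varpi_+(k)}{k\coth kd_1-\lambda_+}.
\]
The denominator has a simple zero at $k=\omega_+$, and the numerator does not vanish there. Hence $\partial_r\mathcal R\ne0$ at $r=0$, and $\Theta\ne0$ for small $r>0$.

The set of parameters of layered fluids is convex. By \eqref{eq:segment}, the real-analytic function $\Theta$ does not vanish identically on any component of $\{\beta_0\ne0\}$, and $\beta_0\not\equiv0$. This proves item (1).

\subsection{Smooth stratifications}

We show that $\Theta$ is continuous in $L^1$. Let $\rho^{(i)}\to\rho$ in $L^1$, with $\rho^{(i)}$ and $1/\rho^{(i)}$ uniformly bounded, and let $\beta_0\ne0$ for $\rho$.

The solutions of the initial value problem for \eqref{eq:ode} depend continuously, in the uniform norm, on the coefficients and on $f$ in $L^1$. So $\DD$ converges locally uniformly, $\DD G$ stays locally bounded, and $\lambda_1,\omega_0,\beta_0$ converge. The bounds for \eqref{eq:data} are then uniform in $i$; for $\tilde G$ this follows from the maximum principle. Moreover, $\tilde G^{(i)}(t)f^{(i)}\to\tilde G(t)f$ in $L^1$ whenever $f^{(i)}$ is bounded in $E$ and tends to $f$ in $L^1$.

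By dominated convergence, each iterate in Theorem~\ref{thm:inner} converges in $L^1(0,d)$ at each $t<1$, and its image under $\QQ$ converges at each $t\le1$. The iteration converges at a rate that is uniform in $i$. Therefore $\Theta(\rho^{(i)})\to\Theta(\rho)$.

This gives the openness in item (2). To prove density, rescale the layered example to depth $d$ and approximate it in $L^1$ by smooth stratifications. We obtain a smooth stratification with $\beta_0\neq0$ and $\Theta\ne0$. We then apply \eqref{eq:segment} to the segment that joins it to any given stratification of class $C^m$. \qed

\end{document}
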